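\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.45cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cind}{\textnormal{c-ind}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\ROrd}{\mathrm{ROrd}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
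\newcommand{\cV}{\mathcal{V}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\hp}{\widehat{\pi}}
\newcommand{\Pb}{\Pi^\bullet}
\newcommand{\tb}{\tau^\bullet}

\begin{document}

\title[A mod-$p$ Hecke eigenspace for $\GL_3(\qp)$]{The constituents of mod-$p$ Hecke eigenspaces for $\GL_3(\qp)$: the split case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rb$ be a generic direct sum of three mod-$p$ characters of $\mathrm{Gal}(\overline{\mathbb{Q}}_p/\qp)$. Let $\Pi$ be the representation of $\GL_3(\qp)$ attached to a globalization of $\rb$ in the mod-$p$ cohomology of a definite unitary group at minimal level. We prove that $\Pi$ has length seven: it is the direct sum of six principal series and one irreducible supersingular representation $\tau$. We also show that $\tau$ has nonsplit extensions, in both directions, with each of the six principal series. This establishes the split case of a prediction of Breuil, Herzig and Schraen.
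\end{abstract}

\maketitle

\section{Introduction}

The mod-$p$ Local Langlands correspondence should attach to an $n$-dimensional mod-$p$ Galois representation $\rb$ a smooth representation $\Pi$ of a $p$-adic $\GL_n$. Hecke eigenspaces in the mod-$p$ cohomology of unitary groups provide candidates for $\Pi$, and a basic problem is to find their irreducible constituents. For $n=2$, finite length is known under genericity hypotheses (\cite{HW}, \cite{BHHMS}, \cite{BHHMS2}, \cite{DLLM}). For $n=3$, one knows the Serre weights of $\Pi$ and its invariants under the first congruence subgroup (\cite{LLLM1}, \cite{LLLM2}, \cite{LLM}), as well as the subrepresentation built from principal series (\cite{BH}, \cite{Enns}). To our knowledge, finite length has not been established in any case with $n\geq 3$.

For $G=\GL_3(\qp)$ and $\rb$ generic and upper-triangular, there is a precise prediction due to Breuil, Herzig and Schraen. It is recorded in \cite[\S 5.5]{Koz} and generalized in \cite[Chapter 2]{BHHMS}. Besides principal series, $\Pi$ should have exactly one supersingular constituent $\tau$. The Serre weights of $\tau$ should be the three ``shadow'' weights of $\rb$, and $\tau$ should admit nonsplit extensions by principal series. Motivated by Schneider's derived equivalence \cite{Sch}, Kozio\l\ \cite{Koz} computed the first pro-$p$-Iwahori cohomology of principal series. He found in it supersingular Hecke modules which match the predicted weights of $\tau$. In this article we use the derived invariants of principal series to prove the prediction when $\rb$ is split.

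Let $\rb=\psi_1\oplus\psi_2\oplus\psi_3$ be generic (Subsection \ref{galois}). Let $M_\infty$ be a minimal patched module for $\rb$ over a ring $R_\infty$, and let $\Pi$ be the associated Hecke eigenspace (Subsection \ref{axioms}). Write $K=\GL_3(\zp)$, let $\Bb$ be the lower-triangular Borel subgroup, and let $\omega$ be the mod-$p$ cyclotomic character. For $w\in \mathfrak{S}_3$, set
$$\pi_w:=\Ind_{\Bb}^G\big(\psi_{w(1)}\omega^{-2}\otimes\psi_{w(2)}\omega^{-1}\otimes\psi_{w(3)}\big).$$

\begin{thm*}[Theorem \ref{mainthm} and Corollary \ref{extcor}]
There is an isomorphism of $G$-representations
$$\Pi~\cong~\tau\oplus\bigoplus_{w\in\mathfrak{S}_3}\pi_w,$$
where $\tau$ is absolutely irreducible and supersingular, of Gelfand--Kirillov dimension $3$. The $K$-socle of $\tau$ is the sum of the three shadow weights of $\rb$. For every $w$, the spaces $\Ext^1_G(\tau,\pi_w)$ and $\Ext^1_G(\pi_w,\tau)$ are one-dimensional.
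\end{thm*}

The proof also shows that $M_\infty$ is flat over $R_\infty$; we assume no bound on Gelfand--Kirillov dimension. We do not treat nonsplit or irreducible $\rb$, and we do not prove that $\tau$ is independent of the globalization.

Here is an outline of the argument. Section \ref{notation} recalls derived ordinary parts and smooth duality, and Section \ref{patched} collects what we need about $M_\infty$. The main arithmetic input is the work of Le--Le Hung--Levin--Morra \cite{LLLM2}. In Section \ref{derived} we replace $\Pi$ by a complex $\Pb$, dual to the derived fiber of $M_\infty$. Tangent vectors to the Galois deformation space act on $\Pb$ in degree $1$, and the cohomology of $\Pb$ in each weight is an exterior algebra on these operators. By locating the cohomology of the $\pi_w$ in these exterior algebras, we obtain a decomposition $\Pb\cong\tb\oplus\bigoplus_w\pi_w$. For each $w$ there is then a single class in $\Hom(\tb,\pi_w[1])$, up to scalar.

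In Section \ref{subreps} we restrict these six classes to subrepresentations of $\tau=\HH^0(\tb)$. For even $w$, the classes are already nonzero on the shadow weights. Smooth duality exchanges even and odd permutations, so we also need an odd class, and this is the heart of the proof. The components of the deformation space attached to the shadow weights are tangent to one another, but differ at second order. We show in Proposition \ref{odd} that this forces an odd class to be nonzero on a suitable subrepresentation. In Section \ref{irred} we deduce that $\tau$ embeds in the third smooth dual of an irreducible representation, and the theorem follows.

The idea of combining duality with ordinary parts to study a Hecke eigenspace comes from the work of Hu--Wang \cite{HW} and Breuil--Herzig--Hu--Morra--Schraen \cite{BHHMS} on $\GL_2$. The latter splits off the principal series in that setting. The link between flatness of $M_\infty$ and Gelfand--Kirillov dimension is due to Gee--Newton \cite{GN}. The second-order geometry that we use is an infinitesimal form of the fact that shadow weights occur at special values of the Fontaine--Laffaille invariant (see \cite{HLM}, \cite{LLLM1}).

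\section{Notation and Preliminaries}\label{notation}

\subsection{Basic notation}

Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\qp$, with uniformizer $\varpi$ and residue field $k$. Representations are smooth and have coefficients in $k$ unless we say otherwise. We write $(-)^\vee$ for the Pontryagin dual.

Let $G=\GL_3(\qp)$ and $K=\GL_3(\zp)$. Let $B$ and $\Bb$ be the upper- and lower-triangular Borel subgroups, and $T$ the diagonal torus. Let $T_0=T\cap K$, and let $T_1$ be its pro-$p$ Sylow subgroup. The Weyl group $W=\mathfrak{S}_3$ has simple reflections $s_1,s_2$, length function $\ell$, and longest element $w_0$. We call $w$ \emph{even} or \emph{odd} according to the parity of $\ell(w)$. Let $Q\supset B$ be the parabolic subgroup with Levi factor $M=\GL_2(\qp)\times\qp^\times$.

We write $\cD$ for the bounded derived category of smooth $G$-representations with admissible cohomology. An undecorated $\Hom$ is taken in the derived category of all smooth $G$-representations. The \emph{dimension} of an admissible representation means its Gelfand--Kirillov dimension. Principal series of $G$ have dimension $3$.

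\subsection{The Galois representation}\label{galois}

We identify characters of $\mathrm{Gal}(\overline{\mathbb{Q}}_p/\qp)$ with characters of $\qp^\times$, with $p$ corresponding to a geometric Frobenius. Fix $\rb=\psi_1\oplus\psi_2\oplus\psi_3$, with restriction to inertia $\omega^a\oplus\omega^b\oplus\omega^c$. \textbf{We assume throughout that $\rb$ is generic, in the sense that}
$$a-b>20,\qquad b-c>20,\qquad a-c<p-20.$$
This is enough to apply the results of \cite{LLLM2}; we have not optimized the constant.

For $w\in W$, set $\chi_w:=\psi_{w(1)}\omega^{-2}\otimes\psi_{w(2)}\omega^{-1}\otimes\psi_{w(3)}$ and $\pi_w:=\Ind_{\Bb}^G(\chi_w)$. The $\pi_w$ are absolutely irreducible and pairwise nonisomorphic. The $K$-socle of $\pi_w$ is the Serre weight $\sigma_w$ whose highest weight is $\chi_w|_{T_0}$. It lies in the lower alcove if $w$ is even, and in the upper alcove if $w$ is odd. The \emph{shadow weights} are the upper alcove weights
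\begin{gather*}
\kappa_1:=F(a+p-2,c+p-2,b-1),\qquad \kappa_2:=F(c+2p-3,b+p-2,a-1),\\
\kappa_3:=F(b+p-2,a-1,c-1).
\end{gather*}
Herzig's set $W^?(\rb)$ of predicted weights \cite{Her09} consists of the six $\sigma_w$ and the three $\kappa_i$. Their highest weights give nine distinct characters of $T_0$.

\subsection{Ordinary parts}

For a standard parabolic subgroup $P$ with unipotent radical $N$, let $\ROrd_P$ be the derived functor of ordinary parts of \cite{HMS}. The group $\HH^i\Ord_P(V)$ is the localization of $\HH^i(N\cap K,V)$ for the Hecke action of the contracting central elements of the Levi factor. On locally admissible representations this is Emerton's functor \cite{Em2}. It preserves admissibility, commutes with filtered unions, and vanishes for $i>\dim N$. For $i=\dim N$ it is a twist of the Jacquet module $V_N$.

We use two results from \cite{HMS} and its appendix. For $X\in\cD$ and any complex $Y$ of smooth representations of the Levi factor,
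\begin{equation}\label{adj}
\RHom_G\big(\Ind_{\overline{P}}^G(Y),X\big)\cong\RHom\big(Y,\ROrd_P(X)\big).
\end{equation}
Moreover, Heyer's left adjoint $\mathrm{L}$ of $\Ind_{\Bb}^G$ \cite{Hey} satisfies second adjointness:
\begin{equation}\label{secondadj}
\mathrm{L}(X)\cong\ROrd_B(X)^{w_0}\otimes\delta\,[3],\qquad \delta:=\omega^{-2}\otimes 1\otimes\omega^2.
\end{equation}
The analogous statements hold for $M$ in place of $G$.

The action of $T$ on $\HH^i\Ord_B(X)$ is locally finite. We define
$$h^i_w(X):=\textnormal{the generalized $\chi_w$-eigenspace of }\HH^i\Ord_B(X),$$
and use the same notation for representations of $M$, with $B\cap M$ in place of $B$. Hauseux's computation \cite[\S 4.2]{Hau} gives
\begin{equation}\label{hauseux}
\dim_k h^i_v(\pi_w)=\begin{cases}1&\textnormal{if}~i=\ell(w^{-1}v),\\ 0&\textnormal{otherwise.}\end{cases}
\end{equation}

Let $\widehat{\chi}_w$ be the injective envelope of $\chi_w$ in the category of smooth $T$-representations. It is a union of finite-dimensional subrepresentations with all constituents equal to $\chi_w$. Set $\hp_w:=\Ind_{\Bb}^G(\widehat{\chi}_w)$. Both $\hp_w$ and $\hp_w/\pi_w$ are unions of successive extensions of $\pi_w$, so $\sigma_w$ is the only weight in their $K$-socles. By \eqref{secondadj},
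\begin{equation}\label{homtohat}
\Hom(X,\hp_w[j])\cong h^{3-j}_{ww_0}(X)^\vee
\end{equation}
for $X\in\cD$. The cohomology of $\mathrm{L}$ commutes with filtered unions, so this also holds when $X$ is a locally admissible representation. We abbreviate
$$\cF_w(X):=\Hom(X,\hp_w[1]).$$

\begin{lemma}\label{extend}
For $v,w\in W$, the restriction map $\cF_w(\hp_v)\to\cF_w(\pi_v)$ is surjective.
\end{lemma}

\begin{proof}
We must show that $h^2_{ww_0}(\pi_v)\to h^2_{ww_0}(\hp_v)$ is injective. If the source is nonzero, then $h^1_{ww_0}(\pi_v)=0$ by \eqref{hauseux}. Hence $h^1_{ww_0}(\hp_v/\pi_v)=0$, which gives the claim.
\end{proof}

For a Serre weight $\sigma$, the algebra $\mathrm{End}_G(\cind_K^G\sigma)$ acts on the finite-dimensional spaces $\Ext^i_K(\sigma,X)$, $X\in\cD$. Let $\T_1,\T_2$ be its standard generators attached to the two noncentral fundamental coweights. The superscript ``ord'' denotes the direct summand on which $\T_1\T_2$ is invertible.

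\begin{lemma}\label{comparison}
Let $\sigma$ be an element of $W^?(\rb)$ or the dual of one, and let $\lambda$ be its highest weight, viewed as a character of $T_0$. There are isomorphisms
$$\Ext^i_K(\sigma,X)^{\mathrm{ord}}\cong\HH^i\RHom_{T_0}\big(\lambda,\ROrd_B(X)\big),$$
natural in $X\in\cD$, under which the Hecke action corresponds to the action of $T$.
\end{lemma}

\begin{proof}
The weight $\sigma$ is regular, so \cite[Theorem 1.2]{HV} gives a Hecke-equivariant isomorphism
$$(\cind_K^G\sigma)[(\T_1\T_2)^{-1}]\cong\Ind_{\Bb}^G(\cind_{T_0}^T\lambda).$$
Apply $\RHom_G(-,X)$ and use \eqref{adj}.
\end{proof}

\subsection{Duality}

Set $\DD X:=\mathrm{R}\underline{\Hom}(X,k)[3]$, the derived smooth dual shifted by $3$. We use the following results of Kohlhaase \cite[\S\S 3--4]{Koh} and Schneider--Sorensen \cite{SS}.
\begin{enumerate}[(D1)]
\item The functor $\DD$ is an anti-equivalence of $\cD$, and $\DD\DD\cong\mathrm{id}$.
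\item Let $V\neq0$ be admissible of dimension $d$. Then $\HH^{j-3}(\DD V)$ vanishes for $j>d$, has dimension at most $j$ for every $j$, and has dimension $d$ for $j=d$.
\item If $Y$ is a finite-dimensional $T$-representation, then $\DD\Ind_{\Bb}^G(Y)\cong\Ind_{\Bb}^G(Y^\vee\otimes\delta)$. In particular, $\DD\pi_w$ is an irreducible principal series.
\end{enumerate}
The group $K$ has dimension $9$, no $p$-torsion, and trivial orientation character. Poincar\'e duality therefore gives:
\begin{enumerate}[(D4)]
\item There are isomorphisms $\Ext^j_K(\sigma^\vee,\DD X)\cong\Ext^{6-j}_K(\sigma,X)^\vee$, natural in $X\in\cD$ and compatible with Yoneda products in the Serre weight $\sigma$.
\end{enumerate}

\subsection{The Levi subgroup}

Set $\Sigma_w:=\Ind_{\Bb\cap M}^M(\chi_w)=\Ord_Q(\pi_w)$, an irreducible representation of $M$. The spaces $h^0_w(\Sigma_w)$ and $h^1_{ws_1}(\Sigma_w)$ are one-dimensional, and all other $h^i_v(\Sigma_w)$ vanish.

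Let $\Sigma$ be an irreducible admissible $M$-representation different from all $\Sigma_w$. By the two adjunctions, $h^0_w(\Sigma)=h^1_w(\Sigma)=0$ for all $w$. Applying the adjunctions again, there are no extensions between $\Sigma$ and $\Sigma_w$ in either direction. Finitely generated admissible $M$-representations have finite length (\cite[Theorem 2.3.8]{Em1}). Consequently every locally admissible $M$-representation splits functorially as $V=V_{\fB}\oplus V'$, where all constituents of $V_{\fB}$ are among the $\Sigma_w$, and $h^i_w(V')=0$ for all $i$ and $w$. The functor $h^0_w$ is left exact and $h^1_w$ is right exact, so:
\begin{enumerate}[(B1)]
\item if $h^0_w(V)=0$ for all $w$, then $V_{\fB}=0$;
\item if $h^1_w(V)=0$ for all $w$ and $V_{\fB}$ has finite length, then $V_{\fB}=0$.
\end{enumerate}

For $X\in\cD$, set $\cV^i(X):=\HH^i\Ord_Q(X)_{\fB}$. This is a cohomological functor. Transitivity of ordinary parts gives natural exact sequences
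\begin{equation}\label{twostep}
0\longrightarrow h^1_w\big(\cV^{i-1}(X)\big)\longrightarrow h^i_w(X)\longrightarrow h^0_w\big(\cV^i(X)\big)\longrightarrow0.
\end{equation}

\begin{lemma}\label{small}
Let $V$ be an admissible $G$-representation.
\begin{enumerate}[(a)]
\item If no $\pi_w$ is a subrepresentation of $V$, then $\cV^0(V)=0$.
\item If no $\pi_w$ is a subquotient of $V$, then $\cV^2(V)=0$.
\item If $V$ has dimension at most $2$, then $h^i_w(V)=0$ for all $i$ and $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $h^0_w(V)=0$ by \eqref{adj}, so (B1) applies.

(b) We may assume that $V$ is finitely generated. Its Jacquet module is then finitely generated and admissible, so $\cV^2(V)$ has finite length. Since $\Hom(V,\hp_w)=0$ for all $w$, equations \eqref{homtohat} and \eqref{twostep} give $h^1_w(\cV^2(V))=h^3_w(V)=0$ for all $w$. Now apply (B2).

(c) Parts (a) and (b) apply to $V$. By (D2), the complex $\DD V$ lives in degrees $\leq-1$, and $\HH^{-1}(\DD V)$ has dimension at most $2$. Using $h^0_w(V)=0$, we get
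$$\Hom_T\big(\chi_w,h^1_w(V)\big)=\Hom(\pi_w,V[1])=\Hom(\DD V,(\DD\pi_w)[1])=\Hom_G\big(\HH^{-1}(\DD V),\DD\pi_w\big)=0.$$
Hence $h^1_w(V)=0$ for all $w$. By \eqref{twostep} and (B1) we have $\cV^1(V)=0$. All $\cV^i(V)$ therefore vanish, and \eqref{twostep} finishes the proof.
\end{proof}

\section{Patched modules}\label{patched}

\subsection{Definitions}\label{axioms}

Let $R_\infty$ be a power series ring in finitely many variables over the framed deformation ring of $\rb$. By genericity it is formally smooth over $\cO$. Let $M_\infty$ be a compact $R_\infty$-module with a commuting action of $G$. For a finite $\cO$-module $V$ with a continuous action of $K$, set $M_\infty(V):=\Hom_K(V,M_\infty^\vee)^\vee$. We call $M_\infty$ a \emph{minimal patched module} if it has the following properties.
\begin{enumerate}[(P1)]
\item It is finitely generated over $R_\infty[[K]]$, and projective as a compact $\cO[[K]]$-module.
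\item Let $\lambda$ be a dominant weight, $\theta$ a tame inertial type, and $V$ a $K$-stable lattice in the associated locally algebraic type. Then $M_\infty(V)$ is a maximal Cohen--Macaulay module, of generic rank at most one, over the potentially crystalline quotient of $R_\infty$ of type $\theta$ and Hodge--Tate weights $\lambda+(2,1,0)$.
\item If $\theta$ is trivial, then the spherical Hecke algebra acts on $M_\infty(V)[1/p]$ through the characteristic polynomial of the crystalline Frobenius, according to the classical Local Langlands correspondence.
\item If $\theta$ is trivial, then all ordinary crystalline points lie in the support of $M_\infty(V)$.
\end{enumerate}
Conventions in the literature differ by duals and twists. In ours, the cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. An ordinary point which is upper-triangular with diagonal characters $(\delta_1,\delta_2,\delta_3)$ corresponds to the character $\delta_1\varepsilon^{-2}\otimes\delta_2\varepsilon^{-1}\otimes\delta_3$ of $T$.

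Such a module is constructed in \cite{CEGGPS} by patching automorphic forms on a definite unitary group. One takes a Fontaine--Laffaille weight at the other places above $p$, so that $R_\infty$ is formally smooth. Properties (P1)--(P3) are proved in \S 2, Lemma 4.18 and Theorem 4.19 of that article. Property (P4) follows from the existence of automorphic lifts on prescribed potentially diagonalizable components \cite[Theorem 4.4.1]{BLGGT}.

\textbf{We fix a minimal patched module $M_\infty$.} Let $R:=R_\infty/\varpi$, with maximal ideal $\fm$ and tangent space $\sT:=(\fm/\fm^2)^\vee$. Set
$$J:=(M_\infty/\varpi)^\vee,\qquad\Pi:=J[\fm].$$
The representation $J$ is locally admissible and injective over $K$, and $\Pi$ is admissible. In the global construction, $\Pi$ is the Hecke eigenspace of the chosen globalization of $\rb$.

\subsection{Serre weights}

We need the following results of Le--Le Hung--Levin--Morra.

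\begin{propn}[\cite{LLLM2}]\label{lllm}\hfill
\begin{enumerate}[(a)]
\item We have $M_\infty(\sigma)\neq0$ if and only if $\sigma\in W^?(\rb)$. In that case $M_\infty(\sigma)\cong R/\fp_\sigma$, where $R/\fp_\sigma$ is regular and $\fp_\sigma$ has height $6$.
\item Let $(\sigma,\sigma')$ be either $(\sigma_w,\sigma_{ws})$ with $s$ a simple reflection, or $(\sigma_w,\kappa_i)$ with $w$ even. Then there is an extension $0\to\sigma\to E\to\sigma'\to0$ of $K$-representations such that $M_\infty(E)$ is a cyclic $R$-module.
\item After possibly adding variables to $R_\infty$, there is an even element $w_1$ and an isomorphism $R/\fp_{\sigma_{w_1}}\cong k[[x,y,z,t_1,\ldots,t_m]]$ under which the image of $\fp_{\kappa_i}$ is the ideal $(z-\gamma_ixy)$. The constants $\gamma_1,\gamma_2,\gamma_3\in k$ are pairwise distinct.
\end{enumerate}
\end{propn}

\begin{proof}
By (P1) and (P2), the functor $M_\infty(-)$ is a minimal patching functor in the sense of \cite[\S 3.5]{LLLM2}. Part (a) is proved in \S\S 3.5--3.6 of that article.

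In (b), the two weights are adjacent in the extension graph and occur in the reduction of a common tame type $\theta$. Let $\Lambda^{\sigma'}$ be the lattice in this type with cosocle $\sigma'$. By the structure theorem for lattices (\emph{op. cit.}, \S 4), the nonsplit extension $E$ is a quotient of $\Lambda^{\sigma'}$. If $\sigma'$ is in the upper alcove, then $M_\infty(\Lambda^{\sigma'})$ is free of rank one over the deformation ring $R_\infty(\theta)$ by \emph{op. cit.}, Theorem 5.1.1.

Otherwise $(\sigma,\sigma')=(\sigma_w,\sigma_{ws})$ with $w$ odd. We choose $\theta$ with shape of length three, so that $\sigma$ and $\sigma'$ are its only weights in $W^?(\rb)$. Then $R_\infty(\theta)$ is a power series ring over $\cO[[u,u']]/(uu'-p)$, and we argue as in \cite[\S 10]{EGS}. We may scale so that $p\Lambda^\sigma\subset\Lambda^{\sigma'}\subset\Lambda^\sigma$. Then $M_\infty(\Lambda^{\sigma'})$ is the kernel of $M_\infty(\Lambda^\sigma)\cong R_\infty(\theta)\to M_\infty(\sigma)$. This kernel is $(u)$ or $(u')$, hence cyclic.

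Part (c) is read off from the deformation ring of identity shape (\cite[\S 3.6]{LLLM2}; see also \cite[\S 8]{LLLM1}). The components of its special fiber belong to the three $\kappa_i$ and the three $\sigma_w$ with $w$ even. In the coordinates used there, take the component $c_{11}=c_{22}=c_{33}=c_{12}=c_{13}=c_{23}=0$, and set $x=c_{21}$, $y=c_{32}$, $z=c_{22}^*c_{31}$. The shadow components meet it in $z=0$, $z=xy$ and $z=\gamma xy$. Here $\gamma$ is a ratio of differences of inertial weights, and $\gamma\neq0,1$ by genericity. These coordinates exist after adding power series variables, which does not change $\Pi$.
\end{proof}

\subsection{The ordinary part}

Let $R/\fa_w$ be the quotient of $R$ on which the universal deformation has a stable full flag, with graded pieces lifting $\psi_{w(1)},\psi_{w(2)},\psi_{w(3)}$ in this order, starting from the subrepresentation. By genericity, $R/\fa_w$ is regular and $\fa_w$ has height $3$. The graded pieces define a character $\chi_w^{\mathrm{univ}}:T\to(R/\fa_w)^\times$ lifting $\chi_w$. The following is a standard consequence of Hida theory (compare \cite{Enns}).

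\begin{propn}\label{ordinary}
We have $\Ord_B(J)\cong\bigoplus_{w\in W}(R/\fa_w)^\vee$, where $T$ acts on the summand indexed by $w$ through $\chi_w^{\mathrm{univ}}$. The ideal $\fp_{\sigma_w}$ is generated by $\fa_w$ and the elements $\chi_w^{\mathrm{univ}}(t)-1$ for $t\in T_1$.
\end{propn}

\begin{proof}
The module $\cN:=\Ord_B(M_\infty^\vee)^\vee$ is projective over $\cO[[T_0]]$, by (P1) (cf. \cite[\S 4.3]{BH}). It is the sum of its localizations $\cN_\chi$ at the finitely many residual eigencharacters $\chi$ of $T$. Let $\lambda$ be a regular dominant weight lifting $\chi|_{T_0}$. The specialization of $\cN_\chi$ at $\lambda$ is $p$-torsion-free. After inverting $p$, Hida's control theorem identifies it with a summand of the ordinary part of $M_\infty(V)[1/p]$, where $V$ has weight $\lambda$ and trivial type.

By (P2) and (P3), the support of this summand is reduced and consists of ordinary crystalline points. At these points, $T$ acts through the graded pieces of the stable flag (\cite[\S 2]{Ger}). Thus $\chi=\chi_w$ for some $w$, and every $w$ occurs by (P4). Moreover, the ideal defining the existence of the flag kills the specialization at $\lambda$, and $T$ acts on it by the universal character. The weights $\lambda$ are Zariski dense and $\cN_{\chi_w}$ is a product of copies of $\cO[[T_1]]$, so the same is true of $\cN_{\chi_w}$.

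Now let $N_w:=\cN_{\chi_w}/\varpi$. Apply Lemma \ref{comparison} in degree $0$ to the representations $J[\fm^n]$. It shows that the $T_1$-coinvariants of $N_w$ form a nonzero direct summand of $M_\infty(\sigma_w)\cong R/\fp_{\sigma_w}$, hence all of it. Since $T_1$ acts through $R$, Nakayama's lemma shows that $N_w$ is a cyclic $R/\fa_w$-module. It is flat over $k[[T_1]]$, so its Krull dimension is $\dim R/\fp_{\sigma_w}+3=\dim R/\fa_w$. As $R/\fa_w$ is a domain, $N_w\cong R/\fa_w$. Taking $T_1$-coinvariants gives the last assertion.
\end{proof}

For $i\neq j$, let $e_{ij}\in\sT$ be a tangent vector representing the nonsplit extension of $\psi_j$ by $\psi_i$, which is unique up to scalar. Set
$$\Phi_w:=\{(w(i),w(j)):i<j\}.$$
For $\sigma\in W^?(\rb)$, let $\sT_\sigma\subset\sT$ be the tangent space of $R/\fp_\sigma$. Let $\sT_w^+$ be the tangent space of $R/\fa_w$. Then:
\begin{enumerate}[$\bullet$]
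\item the $e_\alpha$ with $\alpha\notin\Phi_w$ form a basis of $\sT/\sT_w^+$;
\item if $s$ is simple and $\Phi_w\smallsetminus\Phi_{ws}=\{\alpha\}$, then the image of $\sT_{\sigma_w}$ in $\sT/\sT_{\sigma_{ws}}$ is the line spanned by $e_\alpha$.
\end{enumerate}

\section{The derived eigenspace}\label{derived}

\subsection{Cohomology}

We define
$$\Pb:=\RHom_R(k,J),$$
computed with the Koszul resolution of $k$. It lies in $\cD$, lives in degrees $\geq0$, and satisfies $\HH^0(\Pb)=\Pi$. The algebra $\Ext^*_R(k,k)=\bigwedge^*\sT$ acts on it. In particular, each $e\in\sT$ defines a morphism $e:\Pb\to\Pb[1]$.

Since $J$ is injective over $K$, it is acyclic for $\Hom_K(\sigma,-)$ and for ordinary parts. If $R/I$ is regular with tangent space $\sT'$, then $\Ext^*_R(k,(R/I)^\vee)\cong\bigwedge^*(\sT/\sT')$ as a $\bigwedge^*\sT$-module. Propositions \ref{lllm}(a) and \ref{ordinary} therefore give isomorphisms of $\bigwedge^*\sT$-modules
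\begin{equation}\label{exterior}
\Ext^*_K(\sigma,\Pb)\cong\textstyle\bigwedge^*(\sT/\sT_\sigma)\quad\textnormal{for}~\sigma\in W^?(\rb),\qquad h^*_w(\Pb)\cong\bigwedge^*(\sT/\sT_w^+).
\end{equation}
If $\sigma\notin W^?(\rb)$, then $\Ext^*_K(\sigma,\Pb)=0$. Likewise, the $\chi_w$ are the only characters occurring in $\HH^*\Ord_B(\Pb)$.

We write $\iota_\sigma:\sigma\to\Pb$ for the generator in degree $0$. Lemma \ref{comparison} gives a natural map $\Ext^i_K(\sigma_w,X)\to h^i_w(X)$. For $X=\Pb$ it is $\bigwedge^*\sT$-linear and bijective in degree $0$. Up to a scalar, it is therefore the natural projection of exterior algebras.

For a pair $(\sigma,\sigma')$ as in Proposition \ref{lllm}(b), let $c_{\sigma,\sigma'}\in\Ext^1_K(\sigma',\sigma)$ be the class of $E$. The space $\Hom_K(E,\Pi)$ is one-dimensional, so it equals $\Hom_K(\sigma',\Pi)$. Hence $\iota_\sigma$ does not extend to $E$; that is,
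\begin{equation}\label{nonzeroclass}
\iota_\sigma\circ c_{\sigma,\sigma'}\neq0\quad\textnormal{in}~\Ext^1_K(\sigma',\Pb).
\end{equation}

We will control the higher cohomology of $\Pb$ with the following lemma.

\begin{lemma}\label{artinrees}
Let $J'$ be either $J$ or $\Ord_Q(J)_{\fB}$. Then $\Ext^i_R(k,J')$ has a finite filtration whose graded pieces are subquotients of $J'[\fm]$.
\end{lemma}

\begin{proof}
The dual $N$ of $J'$ is finitely generated over the noetherian ring $R[[K]]$, respectively $R[[K\cap M]]$. Let $C_\bullet$ be the Koszul complex of $N$, with cycles $Z_\bullet$. The ideal $\fm$ is central, so the Artin--Rees lemma gives $\fm^nC_i\cap Z_i\subset\fm Z_i$ for large $n$. The elements of $\fm Z_i$ are boundaries. Thus $\Tor_i^R(k,N)$ injects into $\Tor_i^R(k,N/\fm^nN)$. Dually, $\Ext^i_R(k,J')$ is a subquotient of a finite sum of copies of $J'[\fm^n]$. Finally, each $J'[\fm^{r+1}]/J'[\fm^r]$ embeds in a finite sum of copies of $J'[\fm]$.
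\end{proof}

\subsection{Splitting off the principal series}

By \eqref{adj} and \eqref{exterior}, there is an embedding $\pi_w\hookrightarrow\Pi$, unique up to scalar. The map $\iota_{\sigma_w}$ factors through it.

\begin{lemma}\label{wedge}
Let $v,w\in W$ and $m=\ell(w^{-1}v)$. The map $h^m_v(\pi_w)\to h^m_v(\Pb)$ is injective, and its image is spanned by $\bigwedge_{\alpha\in\Phi_w\smallsetminus\Phi_v}e_\alpha$.
\end{lemma}

\begin{proof}
Let $u\in W$, let $s$ be simple, and write $\Phi_u\smallsetminus\Phi_{us}=\{\alpha\}$. Composition with $c_{\sigma_u,\sigma_{us}}$ is a map
$$\Ext^*_K(\sigma_u,\Pb)\longrightarrow\Ext^{*+1}_K(\sigma_{us},\Pb)$$
which commutes with $\bigwedge^*\sT$ up to sign. By \eqref{nonzeroclass}, it sends $\iota_{\sigma_u}$ to a nonzero vector of $\sT/\sT_{\sigma_{us}}$. This vector has zero exterior product with every element of $\sT_{\sigma_u}$. It is therefore a nonzero multiple of $e_\alpha$.

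Now compose these classes along a reduced expression of $w^{-1}v$. We obtain an element of $\Ext^m_K(\sigma_v,\sigma_w)$ whose image in $\Ext^m_K(\sigma_v,\Pb)$ is a nonzero multiple of the stated exterior product. Its image in $h^m_v(\Pb)$ is nonzero, and by naturality it comes from $h^m_v(\pi_w)$. The latter space is a line, by \eqref{hauseux}.
\end{proof}

\begin{propn}\label{splitting}
There is a complex $\tb\in\cD$, living in degrees $\geq0$, such that
$$\Pb\cong\tb\oplus\bigoplus_{w\in W}\pi_w.$$
It has the following properties.
\begin{enumerate}[(a)]
\item For every $w$, the space $h^i_w(\tb)$ is one-dimensional if $i=1,2$, and zero otherwise. In particular, $\cF_w(\tb)$ is one-dimensional.
\item For $j=0$ and $j=6$, the space $\Ext^j_K(\sigma,\tb)$ is one-dimensional if $\sigma$ is a shadow weight, and zero otherwise.
\end{enumerate}
\end{propn}

\begin{proof}
By Lemma \ref{wedge}, the map $h^3_{ww_0}(\pi_w)\to h^3_{ww_0}(\Pb)$ is an isomorphism of lines. By \eqref{secondadj}, the complex $\mathrm{L}(\Pb)$ lives in degrees $\leq0$, and we obtain a map $\mathrm{L}(\Pb)\to\chi_w$ which is nonzero on $\HH^0(\mathrm{L}(\pi_w))$. Its adjoint $\Pb\to\pi_w$ is nonzero on $\pi_w$. The $\pi_w$ are irreducible and pairwise nonisomorphic, so $\bigoplus_w\pi_w\to\Pb$ is a split monomorphism. Let $\tb$ be a complement.

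The spaces $h^i_w(\Pb)$ have dimensions $1,3,3,1$, and the principal series contribute $1,2,2,1$. This proves (a).

For $j=0,6$ and $\sigma\in W^?(\rb)$, the space $\Ext^j_K(\sigma,\Pb)$ is a line. The $K$-socle of $\pi_w$ is $\sigma_w$, and that of $\DD\pi_w$ is $\sigma_{ww_0}^\vee$ by (D3). Using (D4), we see that the principal series account exactly for the lines with $\sigma\in\{\sigma_w\}_{w\in W}$. This proves (b).
\end{proof}

We fix such a decomposition, and set $\tau:=\HH^0(\tb)$. Thus $\Pi\cong\tau\oplus\bigoplus_w\pi_w$, and $\tau$ has $K$-socle $\kappa_1\oplus\kappa_2\oplus\kappa_3$.

\subsection{The maximal parabolic}

\begin{propn}\label{semisimple}
The $M$-representation $\cV^1(\tb)$ is a quotient of $\bigoplus_{w\in W}\Sigma_w$.
\end{propn}

\begin{proof}
By Lemma \ref{small}(a), we have $\cV^0(\tau)=0$. Hence $\cV^0(\Pi)=\bigoplus_w\Sigma_w$ has finite length. By Lemma \ref{artinrees}, every $\cV^i(\tb)$ has finite length. Since $h^3_w(\tb)=0$ for all $w$, equation \eqref{twostep} and (B2) give $\cV^2(\tb)=0$. Consequently $h^1_w(\cV^1(\tb))=h^2_w(\tb)$.

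For $w\in W$, let $g_w$ be the composite
$$\pi_w\longrightarrow\Pb\xrightarrow{~e_{w(3)w(1)}~}\Pb[1]\longrightarrow\tb[1].$$
We claim that $g_w$ induces an isomorphism $h^1_{ws_1}(\pi_w)\to h^2_{ws_1}(\tb)$. The calculation is the same for all $w$ up to relabeling indices, so take $w=1$. The space $\sT/\sT^+_{s_1}$ has basis $e_{12},e_{32},e_{31}$. By Lemma \ref{wedge}, the line $h^1_{s_1}(\pi_1)$ is spanned by $e_{12}$, and the principal series contribute $e_{12}\wedge e_{32}$ and $e_{32}\wedge e_{31}$ to $h^2_{s_1}(\Pb)$. Thus $e_{31}\wedge e_{12}$ has nonzero image in $h^2_{s_1}(\tb)$, as claimed.

Applying $\cV^0$ to the $g_w$ gives a map $\bigoplus_w\Sigma_w\to\cV^1(\tb)$. By the claim and the naturality of \eqref{twostep}, it is surjective on $h^1_v$ for every $v$. Its cokernel vanishes by (B2).
\end{proof}

\section{Subrepresentations of $\tau$}\label{subreps}

Throughout this section we fix an irreducible subrepresentation $\tau_0\subset\tau$. Admissible representations are artinian, so we may choose a subrepresentation $\tau_1$ of $\tau$ which is minimal subject to the conditions
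$$\tau_0\subset\tau_1\qquad\textnormal{and}\qquad\Hom_G(\pi_w,\tau/\tau_1)=0\quad\textnormal{for all}~w\in W.$$
By minimality,
\begin{equation}\label{minimal}
\textnormal{every nonzero quotient of $\tau_1/\tau_0$ contains some $\pi_w$.}
\end{equation}

\subsection{Preparation}

\begin{lemma}\label{cycling}
The representation $\tau_0$ contains at least two shadow weights.
\end{lemma}

\begin{proof}
Let $\kappa$ be a weight of $\tau_0$. Its highest weight is not of the form $\chi_w|_{T_0}$. By Lemma \ref{comparison} and Proposition \ref{ordinary}, one of $\T_1,\T_2$ therefore kills the line $\Hom_K(\kappa,\tau_0)$. We now use weight cycling \cite[\S 2.3]{EGH}. There is a representation $\Xi\supset\kappa$ of $\GL_3(\mathbb{F}_p)$, induced from an irreducible representation of a maximal parabolic subgroup, such that this Hecke operator factors as
$$\Hom_K(\kappa,\tau_0)\hookrightarrow\Hom_K(\Xi,\tau_0)\xrightarrow{~\mathrm{res}~}\Hom_K(\kappa,\tau_0).$$
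Hence there is a nonzero map $\Xi/\kappa\to\tau_0$. By genericity $\Xi$ is multiplicity free, so the socle of the image contains a weight different from $\kappa$.
\end{proof}

\begin{lemma}\label{rankone}
For every $w\in W$, the restriction map $\cF_w(\tau_1)\to\cF_w(\tau_0)$ has rank at most one.
\end{lemma}

\begin{proof}
Put $v=ww_0$. By \eqref{homtohat}, we must bound the rank of $h^2_v(\tau_0)\to h^2_v(\tau_1)$. Lemma \ref{small}(b) gives $\cV^2(\tau_0)=0$. By \eqref{twostep}, the map therefore factors through $h^1_v(\cV^1(\tau_1))$.

The cone of $\tau_1\to\tb$ lives in degrees $\geq0$, and its cohomology in degree $0$ is $\tau/\tau_1$. By Lemma \ref{small}(a), the functor $\cV^0$ vanishes on this cone, so $\cV^1(\tau_1)\to\cV^1(\tb)$ is injective. By Proposition \ref{semisimple}, the representation $\cV^1(\tau_1)$ is a direct sum of distinct $\Sigma_u$. Hence $\dim_kh^1_v(\cV^1(\tau_1))\leq1$.
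\end{proof}

\subsection{Even classes}

Let $j_w:\Pb\to\pi_w\hookrightarrow\hp_w$ be the projection followed by the inclusion.

\begin{propn}\label{even}
Let $w$ be even, and let $\kappa$ be a shadow weight.
\begin{enumerate}[(a)]
\item The class $j_w\circ\iota_{\sigma_w}\circ c_{\sigma_w,\kappa}\in\Ext^1_K(\kappa,\hp_w)$ is nonzero.
\item The restriction map $\cF_w(\tb)\to\Ext^1_K(\kappa,\hp_w)$ is injective.
\item If $e\in\sT_\kappa$, then $j_w\circ e:\Pb\to\hp_w[1]$ vanishes on $\tb$.
\end{enumerate}
\end{propn}

\begin{proof}
The class $\iota_{\sigma_w}\circ c_{\sigma_w,\kappa}$ is nonzero by \eqref{nonzeroclass}, and it lies in the summand $\Ext^1_K(\kappa,\pi_w)$. This summand injects into $\Ext^1_K(\kappa,\hp_w)$, because $\Hom_K(\kappa,\hp_w/\pi_w)=0$. This proves (a).

By \eqref{exterior}, we have $\iota_{\sigma_w}\circ c_{\sigma_w,\kappa}=e'\circ\iota_\kappa$ for some $e'\in\sT$. The map $\iota_\kappa$ factors through $\tb$. So the element $(j_w\circ e')|_{\tb}$ of the line $\cF_w(\tb)$ is nonzero on $\kappa$, which proves (b). Part (c) follows from (b), since $e\circ\iota_\kappa=0$.
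\end{proof}

\subsection{Odd classes}

\begin{propn}\label{odd}
There is an odd $w$ for which the restriction map $\cF_w(\tb)\to\cF_w(\tau_1)$ is nonzero.
\end{propn}

\begin{proof}
Suppose that this map vanishes for all odd $w$. By Lemma \ref{cycling}, we may choose distinct shadow weights $\kappa,\kappa'$ in $\tau_0$. Let $w_1$ be as in Proposition \ref{lllm}(c), and let $\gamma\neq\gamma'$ be the constants attached there to $\kappa,\kappa'$. We will construct a class
\begin{equation}\label{goal}
\xi\in\cF_{w_1}(\tau_1)\qquad\textnormal{with}\qquad\xi|_\kappa=0\quad\textnormal{and}\quad\xi|_{\kappa'}\neq0.
\end{equation}
A generator $f$ of $\cF_{w_1}(\tb)$ is nonzero on $\kappa$, by Proposition \ref{even}(b). So $f$ and $\xi$ will have linearly independent restrictions to $\tau_0$, contradicting Lemma \ref{rankone}.

\medskip
\noindent\emph{Step 1: a second-order deformation.} Let $S:=k[x,y]/(x^2,y^2)$, with maximal ideal $\fn$. We make $S$ a quotient of $R/\fp_{\sigma_{w_1}}$ by sending $z$ to $\gamma xy$ and each $t_i$ to $0$. Then
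\begin{equation}\label{ideals}
\fp_\kappa S=0\qquad\textnormal{and}\qquad\fp_{\kappa'}S=k\cdot xy.
\end{equation}
The tangent vectors $\partial_x,\partial_y\in\sT$ defined by $S$ lie in $\sT_\kappa$.

Set $X:=\RHom_R(\fn,J)$. The sequence $0\to k\cdot xy\to\fn\to k^{2}\to0$ gives an exact triangle
\begin{equation}\label{triangleX}
(\Pb)^{\oplus2}\longrightarrow X\longrightarrow\Pb\xrightarrow{~(\partial_y,\partial_x)~}(\Pb)^{\oplus2}[1].
\end{equation}
The sequence $0\to\fn\to S\to k\to0$ gives a connecting morphism $o:X\to\Pb[1]$. Its restriction to $(\Pb)^{\oplus2}$ is the connecting morphism for $S/(xy)$, namely $(\partial_x,\partial_y)$. Here we ignore signs, which play no role.

Let $\sigma\in\{\kappa,\kappa'\}$. Since $\fp_\sigma\fn=0$, we have $\Hom_K(\sigma,X)=\fn^\vee$. A linear form with value $1$ on $xy$ gives a lift $\tilde{\iota}_\sigma:\sigma\to X$ of $\iota_\sigma$. The class
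$$o\circ\tilde{\iota}_\sigma\in\Ext^1_K(\sigma,\Pb)=(\fp_\sigma/\fm\fp_\sigma)^\vee=\sT/\sT_\sigma$$
sends $r\in\fp_\sigma$ to the coefficient of $xy$ in the image of $r$ in $S$. By \eqref{ideals}, it is zero for $\sigma=\kappa$ and nonzero for $\sigma=\kappa'$.

For $\sigma=\kappa'$, this linear form factors through the principal ideal $(z-\gamma'xy)$ of $R/\fp_{\sigma_{w_1}}$. It therefore spans the image of $\sT_{\sigma_{w_1}}$ in $\sT/\sT_{\kappa'}$, which is the line $k\partial_z$. The nonzero class $\iota_{\sigma_{w_1}}\circ c_{\sigma_{w_1},\kappa'}$ is killed by $\sT_{\sigma_{w_1}}$, so it spans the same line. Put $\beta:=j_{w_1}\circ o:X\to\hp_{w_1}[1]$. By Proposition \ref{even}(a), we obtain
\begin{equation}\label{betavalues}
\beta\circ\tilde{\iota}_\kappa=0\qquad\textnormal{and}\qquad\beta\circ\tilde{\iota}_{\kappa'}\neq0.
\end{equation}

\medskip
\noindent\emph{Step 2: a pushout.} The map $\tau_1\to\Pb$ need not lift to $X$, so we modify $X$. Set $\hp:=\bigoplus_w\hp_w$ and $j:=(j_w)_w:\Pb\to\hp$. The restriction of $\beta$ to $(\Pb)^{\oplus2}$ is $(j_{w_1}\circ\partial_x,~j_{w_1}\circ\partial_y)$. It vanishes on $(\tb)^{\oplus2}$ by Proposition \ref{even}(c). By Lemma \ref{extend}, it therefore factors through $j^{\oplus2}$.

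Let $Z$ be a homotopy pushout of $X\leftarrow(\Pb)^{\oplus2}\to\hp^{\oplus2}$. The previous paragraph shows that $\beta$ factors through a morphism $\beta':Z\to\hp_{w_1}[1]$. By \cite[Lemma 1.4.4]{Nee}, there is an exact triangle
\begin{equation}\label{triangleZ}
\hp^{\oplus2}\longrightarrow Z\longrightarrow\Pb\xrightarrow{~(j\circ\partial_y,\,j\circ\partial_x)~}\hp^{\oplus2}[1],
\end{equation}
such that the composite $X\to Z\to\Pb$ is the map in \eqref{triangleX}.

\medskip
\noindent\emph{Step 3: construction of $\xi$.} The last map of \eqref{triangleZ} vanishes on $\tau_1$. Indeed, its components at even $w$ vanish on $\tb$ by Proposition \ref{even}(c), and its components at odd $w$ vanish on $\tau_1$ by our assumption. Hence $\tau_1\to\Pb$ lifts to a morphism $\mu:\tau_1\to Z$. Set $\xi:=\beta'\circ\mu$.

Let $\sigma\in\{\kappa,\kappa'\}$. Since $\Hom_K(\sigma,\hp)=0$, the map $\iota_\sigma$ has at most one lift to $Z$. Thus $\mu|_\sigma$ is the image of $\tilde{\iota}_\sigma$, and $\xi|_\sigma=\beta\circ\tilde{\iota}_\sigma$. Now \eqref{goal} follows from \eqref{betavalues}.
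\end{proof}

\section{Irreducibility}\label{irred}

\subsection{The dual complex}

By (D4) and \eqref{exterior}, we have $\Ext^j_K(\sigma^\vee,\DD\tb)=0$ for all $\sigma$ and all $j<0$. Hence $\DD\tb$ lives in degrees $\geq0$. By Proposition \ref{splitting}(b), the representation $\tau':=\HH^0(\DD\tb)$ has $K$-socle $\kappa_1^\vee\oplus\kappa_2^\vee\oplus\kappa_3^\vee$. Fix an irreducible subrepresentation $\tau_0'\subset\tau'$. Dualizing $\tau_0'\to\DD\tb$ gives a morphism
$$u:\tb\longrightarrow A:=\DD\tau_0'.$$

\begin{lemma}\label{dualodd}
For every odd $w$, the map $u^*:\cF_w(A)\to\cF_w(\tb)$ is surjective.
\end{lemma}

\begin{proof}
Put $v=ww_0$, an even element, and write $\DD\pi_w=\Ind_{\Bb}^G(\chi')$. The $K$-socle of this representation is $\sigma_v^\vee$. By (D4) and \eqref{exterior}, the $\bigwedge^*\sT$-module $\Ext^*_K(\sigma_v^\vee,\DD\Pb)$ is dual to an exterior algebra. It is therefore generated by its part in degree $0$, which is $\Hom_K(\sigma_v^\vee,\DD\pi_w)$. Hence the whole module is ordinary, and $T$ acts on it through $\chi'$.

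Choose a shadow weight $\kappa$ with $\kappa^\vee\subset\tau_0'$. Composition with $c_{\sigma_v,\kappa}$ is $\bigwedge^*\sT$-linear, and it is nonzero in degree $0$ by \eqref{nonzeroclass}. So it maps $\Ext^5_K(\sigma_v,\Pb)$ onto the line $\Ext^6_K(\kappa,\Pb)$. By (D4), composition with the dual class is an injective map
$$\Hom_K(\kappa^\vee,\DD\Pb)\longrightarrow\Ext^1_K(\sigma_v^\vee,\DD\Pb).$$
The source of this map comes from $\tau_0'$. Consequently $\Ext^1_K(\sigma_v^\vee,\tau_0')\to\Ext^1_K(\sigma_v^\vee,\DD\tb)$ is nonzero. By the first paragraph, it is nonzero on the generalized $\chi'$-eigenspace of the ordinary part.

Let $X$ be $\tau_0'$ or $\DD\tb$. We have $\Hom_K(\sigma_v^\vee,X)=0$. By Lemma \ref{comparison}, the summand of $\ROrd_B(X)$ on which $T(\mathbb{F}_p)\subset T_0$ acts by $\chi'$ lives in degrees $\geq1$, and
$$\Ext^1_K(\sigma_v^\vee,X)^{\mathrm{ord}}=\Hom_{T_0}\big(\chi',\HH^1\Ord_B(X)\big).$$
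So there is a finite-dimensional subrepresentation $Y'\subset\HH^1\Ord_B(\tau_0')$, with all constituents equal to $\chi'$, whose image in $\HH^1\Ord_B(\DD\tb)$ is nonzero. By \eqref{adj}, we obtain a nonzero composite
$$\Ind_{\Bb}^G(Y')\longrightarrow\tau_0'[1]\longrightarrow(\DD\tb)[1].$$
By (D1) and (D3), its dual gives a nonzero composite $\tb\xrightarrow{u}A\to\Ind_{\Bb}^G(Y)[1]$, where all constituents of $Y$ are equal to $\chi_w$.

Embed $Y$ in $\widehat{\chi}_w^{\oplus m}$ for some $m$. The complex $\mathrm{L}(\tb)$ lives in negative degrees, so $\Hom(\tb,\Ind_{\Bb}^G(\widehat{\chi}_w^{\oplus m}/Y))=0$. The composite therefore remains nonzero as a map to $\hp_w^{\oplus m}[1]$. Thus $u^*\neq0$, and its target is a line.
\end{proof}

\begin{propn}\label{injective}
The map $\HH^0(u):\tau\to\HH^0(A)$ is injective.
\end{propn}

\begin{proof}
Consider the exact triangle of truncations $A_{\leq-1}\to A_{\leq0}\to\HH^0(A)\to A_{\leq-1}[1]$. By (D2), the cohomology groups of $A_{\leq-1}$ have dimension at most $2$. Lemma \ref{small}(c), together with \eqref{adj} and \eqref{homtohat}, gives
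\begin{equation}\label{negligible}
\RHom_G(\pi_w,A_{\leq-1})=0\qquad\textnormal{and}\qquad\cF_w(A_{\leq-1})=0\qquad\textnormal{for all}~w.
\end{equation}

We first show that $\HH^0(A)$ contains no $\pi_w$. By \eqref{negligible}, an embedding $\pi_w\hookrightarrow\HH^0(A)$ would lift to a nonzero map $\pi_w\to A$. Dualizing gives a nonzero map $\tau_0'\to\DD\pi_w$. This is impossible, since these are irreducible representations with different $K$-socles.

Now let $\tau_0\subset\tau$ be any irreducible subrepresentation, and let $\tau_1$ be as in Section \ref{subreps}. By Proposition \ref{odd} and Lemma \ref{dualodd}, the map $\cF_w(A)\to\cF_w(\tau_1)$ is nonzero for some odd $w$. By \eqref{negligible}, the morphism $\tau_1\to A$ does not factor through $A_{\leq-1}$. Since $\tau_1$ is concentrated in degree $0$, this means that $\tau_1\to\HH^0(A)$ is nonzero. If this map killed $\tau_0$, its image would contain some $\pi_w$ by \eqref{minimal}, which we have excluded. So the kernel of $\HH^0(u)$ has no irreducible subrepresentation. Being admissible, it is zero.
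\end{proof}

\subsection{The main theorem}

\begin{lemma}\label{purity}
Suppose that $V$ and $\DD V$ are both admissible representations, concentrated in degree $0$, of dimension at most $3$. If $V_0\subset V$ is a subrepresentation such that $\DD V\to\HH^0(\DD V_0)$ is injective, then $V_0=V$.
\end{lemma}

\begin{proof}
The exact sequence
$$\HH^{-1}(\DD V_0)\longrightarrow\HH^0(\DD(V/V_0))\longrightarrow\DD V\longrightarrow\HH^0(\DD V_0)$$
and (D2) show that $\HH^0(\DD(V/V_0))$ has dimension at most $2$. By (D2) again, $V/V_0$ has dimension at most $2$, so $\DD(V/V_0)$ lives in negative degrees. The morphism $\DD(V/V_0)\to\DD V$ is then zero. By (D1), the quotient map $V\to V/V_0$ is zero.
\end{proof}

\begin{thm}\label{mainthm}
Let $\rb$ be split and generic, and let $M_\infty$ be a minimal patched module for $\rb$. Then
$$\Pi\cong\tau\oplus\bigoplus_{w\in W}\pi_w,$$
where $\tau$ is an absolutely irreducible, admissible, supersingular representation of dimension $3$, with $K$-socle $\kappa_1\oplus\kappa_2\oplus\kappa_3$. Moreover, $\Pb$ is concentrated in degree $0$, and $M_\infty$ is flat over $R_\infty$.
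\end{thm}

\begin{proof}
The decomposition and the socle were obtained in Proposition \ref{splitting}. By Proposition \ref{injective} and (D2), the representation $\tau$ has dimension at most $3$. So does $\Pi$, and by Lemma \ref{artinrees} so does every $\HH^i(\tb)$.

Since $\tb$ lives in degrees $\geq0$, property (D2) shows that $\DD\tb$ lives in degrees $\leq0$ and has cohomology of dimension at most $3$. It also lives in degrees $\geq0$, so $\DD\tb=\tau'$. Dualizing once more gives $\tb=\tau$. Thus $\Pb=\Pi$, and in particular $\Tor_1^R(k,M_\infty/\varpi)=0$. As $M_\infty$ is compact and $\varpi$-torsion-free, it is a product of copies of $R_\infty$, hence flat.

By Proposition \ref{injective}, Lemma \ref{purity} applies to $\tau_0'\subset\tau'$. Hence $\tau'$ is irreducible. Let $\tau_0\subset\tau$ be irreducible. By Proposition \ref{even}(b) we have $\cF_1(\tau_0)\neq0$, so $\tau_0$ has dimension $3$ by Lemma \ref{small}(c). Therefore $\HH^0(\DD\tau_0)\neq0$. The map $\tau'\to\HH^0(\DD\tau_0)$ is surjective, because $\HH^1(\DD(\tau/\tau_0))=0$ by (D2). Since $\tau'$ is irreducible, this map is injective, and Lemma \ref{purity} gives $\tau=\tau_0$. The argument applies after any finite extension of $k$, so $\tau$ is absolutely irreducible.

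It remains to prove supersingularity. We saw in the proof of Lemma \ref{cycling} that one of $\T_1,\T_2$ kills $\Hom_K(\kappa_i,\tau)$. If the other did not, then by Herzig's classification \cite{Her11}, $\tau$ would be parabolically induced from an irreducible supersingular representation of a maximal Levi subgroup. Such a representation has exactly two weights, by \cite{Bre} and the regularity of $\kappa_i$. But $\tau$ has three.
\end{proof}

\subsection{Relation to extensions}

We finish with the consequences for extensions and for the cohomology of principal series.

\begin{cor}\label{extcor}\hfill
\begin{enumerate}[(a)]
\item For every $w\in W$, we have $\dim_k\Ext^1_G(\tau,\pi_w)=\dim_k\Ext^1_G(\pi_w,\tau)=1$.
\item A Serre weight $\sigma$ lies in $W^?(\rb)$ if and only if $\Ext^i_K(\sigma,\pi_w)\neq0$ for some $i$ and $w$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) We have $\tb=\tau$, and $h^0_v(\tau)=h^3_v(\tau)=0$ for all $v$. By \eqref{secondadj} and \eqref{adj}, the two spaces are isomorphic to $h^2_{ww_0}(\tau)^\vee$ and $h^1_w(\tau)$, respectively. These are lines by Proposition \ref{splitting}(a).

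(b) The space $\Ext^i_K(\sigma,\pi_w)$ is a direct summand of $\Ext^i_K(\sigma,\Pb)$, which vanishes for $\sigma\notin W^?(\rb)$. Conversely, $\sigma_w$ occurs in degree $0$, and the shadow weights occur in degree $1$ by Proposition \ref{even}(a).
\end{proof}

For $w=s_1$ and $w=s_2$, part (a) gives the two nonsplit extensions of a supersingular representation by a principal series described conjecturally in \cite[\S 5.5]{Koz}, with $\tau$ having the $K$-socle predicted there.

\end{document}
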